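\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}[theorem]{Result}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PG}{\mathrm{PG}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\Bs}{\mathrm{Bs}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{On the unitals and $t \pmod p$ sets of $\PG(2,p^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A unital of $\PG(2,q^2)$ is a set of $q^3+1$ points that meets every line in $1$ or $q+1$ points. All known examples come from the construction of Buekenhout and Metz, and it is a long-standing problem whether there are others. We prove that there are none if $q$ is a sufficiently large prime. On the way we show that a weighted $t\pmod p$ set of $\PG(2,p^2)$ with $O(p^3)$ points either contains a large part of a line or of a Baer subplane, or lies on a hypersurface of bounded degree in the Andr\'e--Bruck--Bose representation.
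\end{abstract}

\section{Introduction and results}

In this paper $p$ is always a prime and $q$ is a prime power.

\begin{definition}
A \emph{unital} of $\PG(2,q^2)$ is a set $\cU$ of $q^3+1$ points such that every line contains $1$ or $q+1$ of them. The line is called a \emph{tangent} or a \emph{secant} accordingly.
\end{definition}

A point of $\cU$ lies on one tangent and any other point lies on $q+1$ tangents, so the tangents form a unital $\cU^*$ of the dual plane. The classical example is the Hermitian curve. To describe the other known examples, recall the Andr\'e--Bruck--Bose representation. It identifies the affine points of $\PG(2,q^2)$ with those of $\PG(4,q)$, and the points at infinity with the lines of a regular spread of the hyperplane at infinity. The affine lines become the planes that meet this hyperplane in a spread line.

\begin{definition}[Buekenhout \cite{Bu}, Metz \cite{Me}]
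Take a cone over an ovoid in $\PG(4,q)$ that meets the hyperplane at infinity in a spread line. The corresponding point set of $\PG(2,q^2)$ is a unital, called a \emph{Buekenhout--Metz unital}. It is \emph{orthogonal} if the ovoid is an elliptic quadric.
\end{definition}

Hermitian curves are orthogonal Buekenhout--Metz unitals. The main open problem of the area asks whether every unital of $\PG(2,q^2)$ is a Buekenhout--Metz unital; see the monograph \cite{BE}. To our knowledge, the answer has been known only for $q\leq4$, the cases $q=3$ and $q=4$ being computer results \cite{PR,BBPW}. For larger $q$ there are characterisations under additional hypotheses, of which the following are closest to our work.

\begin{result}[Casse, O'Keefe, Penttila \cite{COP}; Quinn, Casse \cite{QC}]
Let $q>2$. If all secants through some point of a unital of $\PG(2,q^2)$ meet it in Baer sublines, then it is a Buekenhout--Metz unital.
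\end{result}

\begin{result}[Ball, Blokhuis, O'Keefe \cite{BBO}]
A unital of $\PG(2,p^2)$ is a Hermitian curve if and only if at least $p(p^2-2)$ secants meet it in Baer sublines.
\end{result}

We solve the problem, with no additional hypothesis, for all large primes.

\begin{theorem}\label{main}
There is a constant $p_0$ such that for every prime $p\geq p_0$, every unital of $\PG(2,p^2)$ is an orthogonal Buekenhout--Metz unital.
\end{theorem}

By the work of Baker and Ebert \cite{BaE}, it follows that for $p\geq p_0$ every unital of $\PG(2,p^2)$ is projectively equivalent to
\[
\{(1:x:\alpha x^2+\beta x^{p+1}+r)\colon x\in\GF(p^2),\ r\in\GF(p)\}\cup\{(0:0:1)\},
\]
where $\alpha,\beta\in\GF(p^2)$ and $(\beta^p-\beta)^2+4\alpha^{p+1}$ is a non-square in $\GF(p)$.

Our starting point is the approach of Bl\'azsik, H\'eger and Sz\H{o}nyi \cite{BHSz} to multiple blocking sets. They keep only the intersection numbers modulo $p$, allow weights, and find that over a prime field this congruence already determines the structure.

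\begin{definition}
A \emph{weighted $t\pmod p$ set} of $\PG(2,p^2)$ is a point set $\cB$ with weights from $\{1,\ldots,p-1\}$ such that the total weight of every line is congruent to $t$ modulo $p$. The points of $\cB$ are counted without their weights.
\end{definition}

A unital is a $1\pmod p$ set. In \cite{BHSz} the Andr\'e--Bruck--Bose representation turns a problem in higher dimension into a planar one. We use it in the other direction, to reach the prime field. By a \emph{hypersurface of type $d$} we mean one given by an equation $\Phi(x,x')=0$, homogeneous of degree $d$ in each of two triples of variables. It contains the point $(x_0:x_1:x_2)$ of $\PG(2,p^2)$ if the equation holds with $x_i'=x_i^p$. A precise setting is given in Section \ref{sec:mod}.

\begin{theorem}\label{modthm}
For every $\kappa>0$ there is a $c>0$ such that the following holds for all large primes $p$. Let $\cB$ be a weighted $t\pmod p$ set of $\PG(2,p^2)$ with at most $\kappa p^3$ points. Suppose that no line and no Baer subplane contains more than $p^2/3$ of them. Then $\cB$ is covered by at most $1/c$ absolutely irreducible hypersurfaces, each of which is defined over $\GF(p)$, has type at most $1/c$, and contains at least $cp^3$ points of $\cB$.
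\end{theorem}

These sets may be about $p$ times larger than small minimal blocking sets, which are also $1\pmod p$ sets and whose linearity was recently proved in almost all cases by Sziklai \cite{Sz}.

Theorem \ref{modthm} is proved in Section \ref{sec:mod}. We read the congruence as a Cayley--Bacharach condition, a point of view on dual codes found in \cite{Co}, and combine it with the method of St\"ohr and Voloch \cite{SV}. In Section \ref{sec:unital} we determine the hypersurfaces that can carry a unital. The main external tools there are Brylinski's Radon transform and Tao's algebraic regularity lemma.

\section{Weighted $t\pmod p$ sets with $O(p^3)$ points}\label{sec:mod}

\subsection{Preliminary notation and results}

Varieties are taken over the algebraic closure of the ground field, so irreducible means absolutely irreducible. Let $\cP=\PP^2\times\PP^2$, with the $\GF(p)$-structure whose Frobenius map is $(x,x')\mapsto(x'^{\,p},x^p)$; powers are taken coordinatewise. The rational points of $\cP$ are the pairs $(x,x^p)$ with $x\in\PG(2,p^2)$, and we identify them with the points of $\PG(2,p^2)$. We write $Y(p)$ for the set of rational points of a variety $Y$.

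A \emph{form of degree $j$} is a bihomogeneous polynomial of bidegree $(j,j)$. The forms of degree one give the Segre embedding $\cP\subset\PP^8$, which is defined over $\GF(p)$ if Hermitian forms are used as coordinates. Degrees of subvarieties refer to this embedding unless stated otherwise. The hyperplane class is $H_1+H_2$, where $H_i$ is the pull-back of a line from the $i$th factor. Conjugation interchanges $H_1$ and $H_2$.

The chart $x_0x_0'\neq0$ is the affine $4$-space of the Andr\'e--Bruck--Bose representation. Let $u_1,\ldots,u_4$ be affine coordinates on it defined over $\GF(p)$. A polynomial of degree $j$ in the $u_i$ is a form of degree $j$, and a form of degree $j$ is a polynomial of degree at most $2j$.

For a closed set $Y\subset\cP$, let $h_Y(j)$ be the dimension of the space of forms of degree $j$ modulo those vanishing on $Y$. Let $\Bs_j(Y)$ be the common zero set of the forms of degree $j$ vanishing on $Y$. Thus $Y\subset\Bs_{j+1}(Y)\subset\Bs_j(Y)$, and the Hilbert functions of $Y$ and $\Bs_j(Y)$ agree up to degree $j$. If a hyperplane $\pi$ contains no component of $Y$, then
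\begin{equation}\label{section}
h_Y(j)-h_Y(j-1)\geq h_{Y\cap\pi}(j).
\end{equation}

\begin{result}[Lang, Weil \cite{LW}]\label{LW}
An $r$-dimensional variety of bounded degree, in a space of bounded dimension, has $O(p^r)$ rational points. If it is irreducible and defined over $\GF(p)$, then it has $p^r+O(p^{r-1/2})$.
\end{result}

\begin{result}[Chardin \cite{Ch}]\label{Chardin}
The Hilbert function of a reduced projective variety of pure dimension $r$ and degree $D$ is at most $D\binom{j+r}{r}$ in degree $j$.
\end{result}

The congruence enters only through the next observation, which is familiar from the theory of the code of the plane.

\begin{lemma}\label{orth}
If $w$ is the weight function of a weighted $t\pmod p$ set, then $\sum_Pw(P)G(P)=0$ for every form $G$ of degree $p-1$.
\end{lemma}
\begin{proof}
Summing over the lines through a point shows that the total weight is $t$ modulo $p$. So the weight off any line is divisible by $p$, and for all $a\in\GF(p^2)^3$ we have
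\[
0=\sum_x w(x)(a\cdot x)^{p^2-1}=\sum_xw(x)(a\cdot x)^{p-1}(a^p\cdot x^p)^{p-1}.
\]
As a polynomial in $a$ this has degree less than $p^2$, so it is the zero polynomial. For multi-indices with $|\alpha|=|\beta|=p-1$, the coefficient of $a^{\alpha+p\beta}$ is $\sum_xw(x)x^\alpha x^{p\beta}$ times two multinomial coefficients that are not divisible by $p$.
\end{proof}

The following is a bihomogeneous version of a standard interpolation lemma; compare \cite{CP}.

\begin{lemma}\label{sep}
Let $P$ be an isolated common zero in $\cP$ of four forms whose degrees add up to $s$. Then some form of degree $s$ vanishes at all the other common zeros but not at $P$.
\end{lemma}
\begin{proof}
Choose a product of two affine planes that contains $P$ and meets every component of the zero set. Let $y_1,\ldots,y_4$ be its coordinates and $f_1,\ldots,f_4$ the forms. The quotient of the polynomial ring by the $f_i$ is a product $A=A_P\times A'$, where $A_P$ is the local ring at $P$. Let $e$ be the identity of $A_P$. Using divided differences write $f_i(y)-f_i(z)=\sum_ja_{ij}(y,z)(y_j-z_j)$, and put $\Delta=\det(a_{ij})$. As a polynomial in $y$, this is a form of degree $s$.

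By Cramer's rule $(y_j-z_j)\Delta=0$ in $A\otimes A$, so $(e\otimes1)\Delta=(1\otimes e)\Delta$. Hence, for any linear functional $\lambda$ on $A_P$, the form $(1\otimes\lambda)\Delta$ is zero in $A'$. By the duality theorem for complete intersections \cite{SS}, the map $\lambda\mapsto(1\otimes\lambda)\Delta$ is an isomorphism from the dual of $A_P$ onto $A_P$. Choose $\lambda$ with image $e$.
\end{proof}

\begin{lemma}\label{curves}\mbox{}
\begin{itemize}
\item[a)] The multiplicities of an irreducible curve $\Gamma\subset\cP$ at its rational points add up to at most $(p+1)\deg\Gamma$.
\item[b)] A reduced, possibly reducible curve $C\subset\cP$ defined over $\GF(p)$ has at most $\frac12(p+1)\deg C$ rational points.
\item[c)] Let $S\subset\cP$ be an irreducible surface defined over $\GF(p)$ with $\deg S<6$ or $H_1H_2S=1$. Then $S$ is a product of two conjugate lines or the graph of a projectivity, and $S(p)$ is a line or a Baer subplane, respectively.
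\end{itemize}
\end{lemma}
\begin{proof}
a) In rational coordinates $X_i$ of $\PP^8$, some $X_i^pX_j-X_iX_j^p$ does not vanish on $\Gamma$. Apply B\'ezout's theorem.

b) Conjugate components have the same rational points, so a) deals with the components that are not defined over $\GF(p)$. Any other component $\Gamma$ has $H_1\Gamma=H_2\Gamma=\frac12\deg\Gamma$. It does not lie on the surface $x'=x^p$, on which $H_2=pH_1$. So some $x_i^px_j'-x_j^px_i'$ does not vanish on $\Gamma$. This polynomial vanishes at all rational points and has $pH_1\Gamma+H_2\Gamma$ zeros on $\Gamma$.

c) Put $a=H_1^2S=H_2^2S$ and $b=H_1H_2S$. Then $\deg S=2a+2b$, and $a\leq b$ by the Hodge index theorem. If $a=0$, then $S$ is a product of two conjugate curves, so $b$ is a square and hence $b=1$. Otherwise $a=b=1$, and $S$ is the graph of a birational map of degree one. In this case $S(p)$ is the set of fixed points of a Baer involution.
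\end{proof}

All other surfaces have few rational points compared with their degree. The proof adapts the idea of \cite{SV}.

\begin{lemma}\label{SV}
Let $f,g\in\GF(p)[u_1,\ldots,u_4]$ have degree at most $e$, and let $S\subset\cP$ be the closure of an irreducible surface on which $f=g=0$. Let $X$ be the set of affine rational points of $S$ at which $\partial(f,g)/\partial(u_3,u_4)\neq0$. If $\deg S\geq6$, then
\[
|X|\leq\left(\tfrac16+O(e/p)+O(p^{-1/2})\right)p^2\deg S,
\]
with absolute implied constants.
\end{lemma}
\begin{proof}
We may assume that $p$ is large and $X\neq\emptyset$. The points of $X$ are smooth points of $f=g=0$, so $S$ is defined over $\GF(p)$, and $u_1,u_2$ are local coordinates on $S$ at these points. By Result \ref{LW} we may assume that $\deg S>120$. Suppose that a form $E$ does not vanish on $S$, and that its restriction to $S$ has order at least $\mu$ at each point of $X$. Applying Lemma \ref{curves} a) to the components of its divisor gives
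\begin{equation}\label{mult}
\mu|X|\leq(p+1)\deg E\deg S.
\end{equation}

Let $\varphi_1,\ldots,\varphi_r$ be forms of degree $120$, defined over $\GF(p)$, that are a basis modulo the forms vanishing on $S$. A set of more than $120$ points has $h(j)\geq j+1$ for $j\leq120$. So using \eqref{section} twice we get $r\geq\binom{123}{3}>\binom{721}{2}$; also $r=O(1)$. Let $K=\GF(p)(S)$, and let $D_1,D_2$ be the partial derivatives of $K$ with respect to $u_1,u_2$. Derivatives of bounded order of a polynomial of degree $O(e)$ are quotients of polynomials of degree $O(e)$. The $\binom{721}{2}$ equations
\[
\sum_ia_iD^\alpha\varphi_i=0\qquad(|\alpha|<720)
\]
therefore have a non-zero solution $a\in K^r$ given by polynomials of degree $O(e)$.

Put $E=\sum a_i\varphi_i^p$, a form of degree $120p+O(e)$. Let $P\in X$, and let $\mathfrak m$ be its maximal ideal on $S$. As $P$ is rational, $\varphi_i^p\equiv\varphi_i(P)$ modulo $\mathfrak m^p$. With $u=(u_1,u_2)$, Taylor's formula gives
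\[
\varphi_i(P)\equiv\sum_{|\alpha|<720}\frac{(u(P)-u)^\alpha}{\alpha!}D^\alpha\varphi_i\pmod{\mathfrak m^{720}}.
\]
Thus $E\in\mathfrak m^{720}$, and we are done by \eqref{mult} unless $E$ vanishes on $S$.

Suppose that it does. Let $N\subset K^r$ be spanned by $a$ and all its derivatives; those of order at most $r$ suffice. Every vector of $N$ is orthogonal to $(\varphi_1^p,\ldots,\varphi_r^p)$. Consider the basis of $N$ in reduced echelon form. A derivative of a basis vector lies in $N$ and is zero in every pivot position, so it is zero. Hence all entries of the basis lie in $K^p$. They are not all constant, as the $\varphi_i$ are linearly independent. So we have a non-constant element $G_1/G_2$ of $K^p$, where $G_1,G_2$ are polynomials of degree $O(e)$ over $\GF(p)$.

Now take $E'=G_2\prod_{\lambda\in\GF(p)}(G_1-\lambda G_2)$, which does not vanish on $S$. At a point of $X$, either all $p+1$ factors vanish, or one of them vanishes and is a unit times a $p$th power. So $E'$ has order at least $p$ there, and \eqref{mult} gives $|X|=O(ep\deg S)$.
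\end{proof}

\subsection{Proof of Theorem \ref{modthm}}

\textbf{General notation and assumptions.} Let $\varepsilon>0$ be a small absolute constant, let $p$ be large in terms of $\varepsilon$ and $\kappa$, and put $m=\lfloor\varepsilon p\rfloor$. As $\binom{m+2}{2}^2>|\cB|$, we have $\Bs_m(\cB)\neq\cP$. Let $D$ be the union of the three-dimensional components of $\Bs_m(\cB)$. The main task is to show that $\cB\subset D$.

\begin{definition}
A \emph{word of order $n$} is a non-zero function $w$ from the rational points of the affine chart to $\GF(p)$ such that $\sum_P w(P)G(P)=0$ for all forms $G$ of degree at most $n$.
\end{definition}

If a polynomial of degree $e$ over $\GF(p)$ does not vanish on the whole support of $w$, then multiplying $w$ by it gives a word of order $n-e$. We use this change of weights to discard unwanted points.

\begin{proposition}\label{prepare}
Suppose that $\cB\not\subset D$. Then there are an integer $M=O(m)$, with an absolute implied constant, and a word of order $p-M$ with support $X\subset\cB$, such that $\dim\Bs_M(X)\leq2$ and
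\[
|X\cap S|\leq0.17p^2\deg S
\]
for every two-dimensional component $S$ of $\Bs_M(X)$.
\end{proposition}
\begin{proof}
Choose the chart so that it contains a point of $\cB\setminus D$. By Lemma \ref{orth}, applied to multiples of $x_0x_0'$, the weights of the affine points give a word of order $p-2$. Multiply it by the greatest common divisor of the forms of degree $m$ vanishing on $\cB$. From now on $X$ denotes the support of the current word. The polynomials of degree at most $2m$ vanishing on $X$ have no common factor, and this remains true when $X$ shrinks.

\emph{Step 1.} Let $f$ be a non-zero polynomial over $\GF(p)$ of least degree vanishing on $X$. As $\deg f<p$, some partial derivative, say $\partial_4f$, does not vanish on all of $X$. Multiply the word by it. Now every point of $X$ lies on just one irreducible factor of $f$, which is therefore defined over $\GF(p)$. Choose one such factor $f_1$, of degree $e_1$, and multiply the word by $f/f_1$. If a non-zero polynomial of degree less than $e_1/2$ vanishes on the new support, repeat this step. The degrees are halved at each repetition, so the total loss of order is $O(m)$. In the end $f_1=0$ and $\partial_4f_1\neq0$ at every point of $X$, and no non-zero polynomial of degree less than $e_1/2$ vanishes on $X$.

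\emph{Step 2.} Let $f_2$ be a polynomial over $\GF(p)$ of least degree $e_2$ that vanishes on $X$ and is not divisible by $f_1$. Then $e_1/2\leq e_2\leq2m$, and $\dim\Bs_{2m}(X)\leq2$. The derivations $\delta_i=(\partial_4f_1)\partial_i-(\partial_if_1)\partial_4$, $1\leq i\leq3$, are tangent to $f_1=0$. Consider the polynomials obtained by applying at most $48$ of them in succession to $f_2$. These have degree $O(m)$.

\textbf{Case 1: all these polynomials vanish on $X$.} Let $S'$ be the union of those surfaces in their common zero set on $f_1=0$ that are not contained in $\partial_4f_1=0$. Along each of these surfaces, the restriction of $f_2$ to $f_1=0$ vanishes to order at least $49$. So the closure of $S'$ in $\PP^4$ has degree at most $e_1e_2/49$. By Result \ref{Chardin}, the polynomials of degree less than $e_2$ span a space of dimension at most $e_1e_2^3/49$ on $S'$. On $f_1=0$ they span a space of dimension at least
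\[
\frac{\min(e_1,e_2)}{e_2}\binom{e_2+3}{4}\geq\frac{e_1e_2^3}{48}.
\]
So one of them vanishes on $S'$ and is not divisible by $f_1$, and we may take it over $\GF(p)$. By the choice of $e_2$ it does not vanish on all of $X$. Multiply the word by it. Then, for a suitable $M=O(m)$, no two-dimensional component of $\Bs_M(X)$ meets $X$.

\textbf{Case 2: one of them does not vanish on $X$.} Take one obtained with the fewest derivations, and write it as $\delta_3g$, say. Then $g$ vanishes on $X$. Multiply the word by $\delta_3g=\pm\partial(f_1,g)/\partial(u_3,u_4)$. For a suitable $M=O(m)$, a two-dimensional component $S$ of $\Bs_M(X)$ that meets $X$ is a component of $f_1=g=0$ through a smooth rational point. So it is defined over $\GF(p)$. If $\deg S\geq6$, the bound follows from Lemma \ref{SV}, as $\varepsilon$ is small. Otherwise $S(p)$ is a line or a Baer subplane by Lemma \ref{curves} c), and $|X\cap S|\leq p^2/3\leq0.17p^2\deg S$.
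\end{proof}

\begin{proposition}\label{covered}
$\cB\subset D$.
\end{proposition}
\begin{proof}
Suppose not, and take the word $w$, its support $X$ and the number $M$ from Proposition \ref{prepare}. Put $n_1=\lfloor0.45p\rfloor$ and $n_2=\lfloor(p-M)/2\rfloor$. Let $S$ be the union of the two-dimensional components of $\Bs_{n_1}(X)$. Let $C$ be the union of those one-dimensional components of $\Bs_{n_2}(X)$ that do not lie in $S$. Choose general forms $g_1,g_2,g_3,g_4$ vanishing on $X$, of degrees $M,M,n_1,n_2$. Then $g_1=g_2=0$ is a surface, and $g_1=g_2=g_3=0$ has dimension at most one outside $S$.

A point of $X$ outside $S\cup C$ would be an isolated common zero of the $g_i$. Since $2M+n_1+n_2\leq p-M$, Lemma \ref{sep} would then contradict the definition of a word. So $X\subset S\cup C$, and by Lemma \ref{curves} b),
\begin{equation}\label{upper}
0<|X|\leq0.17p^2\deg S+\tfrac12(p+1)\deg C.
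\end{equation}

We turn to a lower bound. Let $\pi,\pi',\pi''$ be general linear forms, and put $Y=(S\cup C)\cap\pi$ and $s=2M+n_1+1$. By Lemma \ref{sep} for $g_1,g_2,\pi,\pi'$, the $\deg S$ points of $S\cap\pi\cap\pi'$ impose independent conditions in every degree at least $2M+2$. So $h_{S\cap\pi}(s)\geq n_1\deg S$ by \eqref{section}. By the same lemma for $g_1,g_2,g_3,\pi$, each of the $\deg C$ points of $C\cap\pi$ is separated from the rest of $Y$ by a form of degree $s$. Hence
\[
h_Y(s)\geq n_1\deg S+\deg C,\qquad h_{C\cap\pi}(j)=\deg C\quad(j\geq s).
\]

The homogeneous coordinate ring of $\cP$ is Cohen--Macaulay, with Hilbert series $(1+4z+z^2)/(1-z)^5$. So its quotient by $g_1,g_2,\pi,\pi',\pi''$ is zero in degrees greater than $2M$. It follows that, in the coordinate ring of $Y$ modulo $\pi'$, multiplication by $\pi''$ maps onto degree $j$ for all $j>2M$. The degree $j$ part of this ring has dimension $h_Y(j)-h_Y(j-1)$. Thus $h_Y$ is concave from $2M$ on, and
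\[
h_Y(j)\geq\frac{j-2M}{n_1+1}\,h_Y(s)\qquad(2M\leq j\leq s).
\]

Apply \eqref{section} to $S\cup C\subset\Bs_{n_1}(X)$ for $j\leq n_1$, and to $\Bs_{n_2}(X)$ for $s<j\leq n_2$. We obtain
\[
h_X(n_2)\geq\frac{(n_1-2M)^2}{2(n_1+1)}\,(n_1\deg S+\deg C)+(n_2-s)\deg C.
\]
The functions on $X$ given by forms of degree $n_2$ are a totally isotropic subspace for the non-degenerate bilinear form $\sum_{P\in X}w(P)f(P)g(P)$. Therefore
\[
|X|\geq2h_X(n_2)\geq(0.2025-O(\varepsilon))\,p^2\deg S+(0.55-O(\varepsilon))\,p\deg C.
\]
For small $\varepsilon$ this contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modthm}]
We may assume that $\cB\neq\emptyset$. The hypersurface $D$ is defined over $\GF(p)$, so it has some type $d\leq m$. We have
\[
\kappa p^3\geq h_\cB(m)\geq h_D(m)=\binom{m+2}{2}^2-\binom{m-d+2}{2}^2\geq\frac{dm^3}{4},
\]
so $d$ is bounded. Let $V$ be a component of $D$, and let $G$ be a form of degree $m-d$ vanishing on $\cB\cap V$. Multiply $G$ by a form of degree $d$ that vanishes on the other components but not on $V$. The product vanishes on $\cB$ by Proposition \ref{covered}, hence on $D$. So $G$ vanishes on $V$, and
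\[
|\cB\cap V|\geq h_V(m-d)\geq\binom{m-d+3}{3}\geq cp^3
\]
for a suitable $c$. Finally, $V$ is defined over $\GF(p)$. Otherwise its rational points would lie in its intersection with a conjugate, and there would be only $O(p^2)$ of them.
\end{proof}

\section{On the unitals of $\PG(2,p^2)$}\label{sec:unital}

\subsection{Preliminary notation and results}

Let $\cU$ be a unital. Counting tangents through points gives, for any point set $Y$,
\begin{equation}\label{tangents}
\sum_{\ell\in\cU^*}|\ell\cap Y|=(p+1)|Y|-p\,|\cU\cap Y|.
\end{equation}
If $Y$ is a Baer subplane, the left side is at least $p^3+1$, which gives the well-known bound $|\cU\cap Y|\leq2p+2$. So Theorem \ref{modthm} applies to $\cU$, and to $\cU^*$ in the dual variety $\cP^*=\PP^{2*}\times\PP^{2*}$. We call the resulting irreducible hypersurfaces the \emph{sheets} of $\cU$ and of $\cU^*$. Everything we prove about sheets also holds with $\cU$ and $\cU^*$ interchanged.

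\medskip
\textbf{General notation and assumptions.} Suppose that Theorem \ref{main} fails for infinitely many primes. Choose a counterexample $\cU$ for each of them, and fix a non-principal ultrafilter on these primes. From now on, statements about $p$, including $o(\cdot)$ and $O(\cdot)$ estimates, are meant along this ultrafilter.

The ultraproduct $F$ of the fields $\GF(p)$ has characteristic zero and a unique quadratic extension. The number and the types of the sheets are bounded, so the sheets define irreducible hypersurfaces over $F$, which we denote by the same letters. Geometric arguments take place over $\overline F$, where resolution of singularities and generic smoothness are available. Conversely, varieties and maps over $F$ give varieties and maps of bounded degree over $\GF(p)$, with the same dimensions and irreducibility properties, and we count points on those.

We need the following results. The \emph{Radon transform} of a complex of $l$-adic sheaves on $\PP^2\times S$ is the complex on $\PP^{2*}\times S$ obtained by pulling back to the variety of incident point-line pairs and pushing forward. By the \emph{constituents} of a complex we mean the simple subquotients of its perverse cohomology sheaves, counted with multiplicity.

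\begin{result}[Brylinski \cite{Br}; see {\cite[Chapter IV]{KW}}]\label{Radon}
The Radon transform of a simple perverse sheaf on $\PP^2\times S$ has at most one constituent that is not, up to shift, pulled back from $S$.
\end{result}

Below, \emph{definable} means definable over $\GF(p)$ by a first-order formula of bounded length, with parameters.

\begin{result}[Tao \cite{Tao}]\label{Tao}
Let $A$ and $E\subset A\times A$ be definable. There are two partitions of $A$ into boundedly many definable sets $A_i$ and $A_j'$, and numbers $0\leq d_{ij}\leq1$, such that
\[
|E\cap(X\times X')|=d_{ij}|X||X'|+O(p^{-1/4}|A|^2)
\]
for all subsets $X\subset A_i$ and $X'\subset A_j'$.
\end{result}

\begin{result}[Fried, Sacerdote \cite{FS}]\label{FS}
Let $A$ be an irreducible variety over $F$. For every definable subset of $A(p)$ there is a finite Galois \'etale cover of a dense open subset of $A$, such that on this open subset membership depends only on the Frobenius class of the point.
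\end{result}

For $b=(\ell,\ell')\in\cP^*$ and $V\subset\cP$, let $V_b=V\cap(\ell\times\ell')$. If $b$ is rational, then $V_b(p)$ is the intersection of $V(p)$ with the line $b$. For $v=(x,x')\in\cP$, let $v^\perp\subset\cP^*$ be the surface of all $(\ell,\ell')$ with $x\in\ell$ and $x'\in\ell'$.

The \emph{Gauss map} of a sheet with equation $\Phi(x,x')=0$ is the rational map $\gamma=(\partial_x\Phi,\partial_{x'}\Phi)$ to $\cP^*$. Neither gradient vanishes identically on the sheet, since $\Phi$ has positive degree in both $x$ and $x'$. The map is defined over $F$, and $\gamma(v)\in v^\perp$ by Euler's identity. The Gauss map of a sheet $V^*$ of $\cU^*$ is denoted by $\gamma^*$.

Let $W$ be a smooth irreducible projective threefold with a morphism onto a sheet $V$ of $\cU$, and let $W_b$ be the scheme-theoretic preimage of $\ell\times\ell'$. The $W_b$ are the fibres of a projective morphism $\rho\colon\cC\to\cP^*$. Here $\cC$ is a $\PP^1\times\PP^1$-bundle over $W$, so it is smooth. By two applications of Bertini's theorem the general fibre is a smooth irreducible curve. Hence all fibres are connected.

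Let $w\in W_b$ lie over $(x,x')$. It is a critical point of $\rho$ if and only if $\lambda\,d(\ell\cdot x)+\mu\,d(\ell'\cdot x')=0$ on $T_wW$ for some $(\lambda,\mu)\neq(0,0)$. In this case the covector $(\lambda x,\mu x')$ at $b$ annihilates the image of $d\rho$. If $b$ is a general point of an irreducible variety $Z\subset\cP^*$, then this image contains $T_bZ$, by generic smoothness applied to a stratification of $\rho^{-1}(Z)$. Thus
\begin{equation}\label{conormal}
(\lambda x,\mu x')\text{ is conormal to $Z$ at $b$.}
\end{equation}

\begin{lemma}\label{gauss}
Let $V^*$ be a sheet of $\cU^*$, and let $b=(\ell,\ell')$ be a general point of it.
\begin{itemize}
\item[a)] Every critical point of $\rho$ on $W_b$ lies over $\gamma^*(b)$.
\item[b)] If $b\in v^\perp\subset V^*$, then $v=\gamma^*(b)$.
\item[c)] The image of $\gamma^*$ has dimension at least two.
\item[d)] The surface $\ell\times\ell'$ misses any given closed set $\Sigma$ of dimension at most one.
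\end{itemize}
\end{lemma}
\begin{proof}
Part a) is \eqref{conormal} for $Z=V^*$. Part b) holds because the conormal vectors of $(x,x')^\perp$ are the vectors $(\lambda x,\mu x')$.

If c) were false, the image would have $O(p)$ rational points. All but $O(p^2)$ of the at least $cp^3$ tangents in $V^*$ pass through one of these points, while each point is on at most $p+1$ tangents. This is a contradiction.

If d) were false, then by a dimension count $V^*$ would be the union of the surfaces $v^\perp$ with $v$ on a curve in $\Sigma$. This contradicts b) and c).
\end{proof}

\subsection{The sheets of a unital}

Fix a sheet $V$ of $\cU$, of type $d$. Let $W\to V$ be a resolution of singularities defined over $F$ that is an isomorphism over the smooth locus of the normalisation. It is finite outside a closed set $\Sigma\subset V$ of dimension at most one. Let $g$ be the genus of $W_b$ for general $b\in\cP^*$.

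\begin{proposition}\label{split}
There is a sheet $V^*$ of $\cU^*$ with the following property. For general $b\in V^*$, the curve $W_b$ consists of two smooth curves $C_1,C_2$ of genus $g/2$ that meet transversally in a single point. Moreover, $H_1C_1=H_2C_2$ and $H_1C_2=H_2C_1$.
\end{proposition}
\begin{proof}
By \eqref{tangents} and Result \ref{LW}, a tangent contains on average at most $(1-c+o(1))p$ points of $V(p)$. If $V_b$ has an irreducible component defined over $\GF(p)$, then it has at least $p-O(\sqrt p)$ rational points. So a positive proportion of the tangents $b$ give no such component. Let $V^*$ be a sheet containing a positive proportion of these. Then the $F$-rational points $b$ for which no component of $V_b$ is defined over $F$ are Zariski dense in $V^*$.

Let $b\in V^*$ be general. By Lemma \ref{gauss} d) and a), the map $W_b\to V_b$ is finite and $W_b$ contains only finitely many critical points. So $W_b$ is a reduced connected curve of arithmetic genus $g$, and it has $k\geq2$ components. As $V^*$ dominates both factors of $\cP^*$, the line $\ell'$ is general. Hence the preimage $T\subset W$ of $\PP^2\times\ell'$ is a smooth irreducible surface containing $W_b$.

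Apply Result \ref{Radon} to the intersection complex of $V$, first in one factor and then in the other. The transform in the second factor preserves the property of being pulled back from that factor. So the resulting complex on $\cP^*$ has at most one constituent that is not pulled back from a factor. Outside $\Sigma$, the intersection complex is a shift of the push-forward of the constant sheaf $\Lambda=\overline{\mathbb Q}_l$ from $W$. Hence on a small Zariski neighbourhood $\Omega$ of the generic point of $V^*$, our complex is a shift of $R\rho_*\Lambda$.

After shrinking $\Omega$, the decomposition theorem \cite{BBD} gives
\[
R\rho_*\Lambda|_\Omega\cong\Lambda\oplus j_*L[-1]\oplus\Lambda[-2]\oplus N[-2].
\]
Here $j$ is the inclusion of $\Omega\setminus V^*$, and $L$ is the semisimple local system of rank $2g$ formed by the first cohomology groups of the smooth fibres. The last term $N$ is the local system of rank $k-1$ on $\Omega\cap V^*$ given by the permutation representation on the components of $W_b$, with one trivial summand removed.

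The equation of $V^*$ has positive degree in both $\ell$ and $\ell'$. So no constituent of $N$ is pulled back from a factor. Consequently $N$ is irreducible, and every summand of $L$ is pulled back from a factor. Thus $L$ is unramified at the generic point of $V^*$, and $\dim H^1(W_b)=2g$.

Let $g_i$ be the geometric genera of the components of $W_b$. For a singular point $P$, let $r_P$ be the number of branches and $\delta_P\geq r_P-1$ the delta invariant. Put $\tau=\sum(r_P-1)-(k-1)\geq0$. Then
\[
\dim H^1(W_b)=2\sum g_i+\tau,\qquad g=\sum g_i+\tau+\sum(\delta_P-r_P+1).
\]
So $\tau=0$ and $\delta_P=r_P-1$ for all $P$. On a smooth surface this means that all singularities are nodes and that the dual graph is a tree. The monodromy group acts on this tree. If $k\geq3$, the irreducibility of $N$ makes the action $2$-transitive on the vertices, which is impossible. So $k=2$.

Finally, take $b$ in the dense set of $F$-rational points found above. Then $C_1$ and $C_2$ are conjugate over the unique quadratic extension of $F$, and this conjugation also interchanges $H_1$ and $H_2$. This gives the assertions on the genera and the degrees.
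\end{proof}

We keep the notation $V^*$, $T$, $C_1$, $C_2$. On $T$ we have $H_1=C_1+C_2$, $C_1C_2=1$, $H_1^2=H_1H_2=d$ and $H_2^2=0$.

\begin{lemma}\label{types}
One of the following holds.
\begin{itemize}
\item[a)] $d=1$.
\item[b)] $d=2$, $g=0$ and $C_1^2=C_2^2=0$.
\item[c)] $d=4$, and $C_1$ and $C_2$ are numerically equivalent on $T$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $a_i=H_1C_i=C_i^2+1$, with $0\leq a_1\leq a_2$. Then $d=a_1+a_2$, $H_2C_1=a_2$ and $H_2C_2=a_1$. We use the Hodge index theorem in each case.

If $a_1\geq2$, then $1\leq C_1^2C_2^2\leq(C_1C_2)^2=1$, and we get c). If $a_1=0$, then $H_2C_2=0$ forces $C_2^2\leq0$, so $d=1$.

Let $a_1=1$. Then $C_1$ maps isomorphically onto a line, so both curves have genus zero. Write
\[
H_2=\bigl(1-(d-1)(d-2)\bigr)C_1+(d-1)C_2+R.
\]
Then $RC_1=RC_2=0$, so $R^2\leq0$. From $0=H_2^2=(d-1)(2-(d-1)(d-2))+R^2$ we get $d\leq3$. If $d=3$, then $R$ is numerically trivial, so $H_2\equiv2C_2-C_1$, and adjunction gives $K_TH_2=-6+2=-4$. But the fibration $T\to\ell'$ has the section $C_2$. So its general fibre is connected, and $K_TH_2\geq-2$. This contradiction leaves b).
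\end{proof}

\begin{lemma}\label{nondeg}
The Gauss map of every sheet is generically finite.
\end{lemma}
\begin{proof}
It suffices to treat $V$. Suppose that the closure $Z$ of the image of $\gamma$ has dimension less than three. By the dual of Lemma \ref{gauss} c), it is a surface. Let $z=(\ell,\ell')$ be a general point of $Z$, and let $N_z$ be the two-dimensional conormal space of $Z$ at $z$.

The general points $(x,x')$ of the curve $\gamma^{-1}(z)$ are critical points of $W_z$ with $\lambda\mu\neq0$. So $(\lambda x,\mu x')\in N_z$ by \eqref{conormal}. The projections of $N_z$ to the cotangent planes of the two factors have equal rank, because $Z$ is defined over $F$. As $(x,x')$ moves, this rank is two. It follows that $Z$ dominates the second factor, and that $\gamma^{-1}(z)$ gives a curve $E\subset W$ with $H_1E=1$.

Since $\ell'$ is general, we may use it in the definition of $T$. The divisor $W_z$ of class $H_1$ on $T$ is singular along $E$, so $H_1-2E$ is effective. In case a) of Lemma \ref{types} this contradicts $H_1^2=1$. In case b) the $C_i$ are nef and $H_1C_i=1$, so $EC_1=EC_2=0$, which contradicts $H_1E=1$. In case c) the number $H_1E=2C_1E$ is even, again a contradiction.
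\end{proof}

\begin{proposition}\label{one}
The unital $\cU$ has only one sheet.
\end{proposition}
\begin{proof}
Suppose that $V'\neq V$ is another sheet. We show that the points of $\cU\cap V'$ are evenly distributed on the lines of $V^*(p)$. This is impossible, since at least $cp^3$ of these lines are tangents.

\emph{Step 1: irreducibility.} For general $b\in V^*$ the node of $W_b$ lies over $\gamma^*(b)$. So $\gamma^*$ maps into $V$, and its image is dense there by Lemma \ref{nondeg}. Hence $\gamma^*(b)\notin V'$ for general $b\in V^*$. Let $W'$ be any smooth irreducible projective threefold mapping onto $V'$. By Lemma \ref{gauss} a) and connectedness,
\begin{equation}\label{irred}
W'_b\text{ is a smooth irreducible curve for general }b\in V^*.
\end{equation}
In particular, a general $b\in V^*$ is not in the image of the Gauss map of $V'$. This image is three-dimensional, so it is not contained in $V^*$. By the dual argument, $V^*\cap v^\perp$ is an irreducible curve for general $v\in V'$.

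Consider the incident pairs in $V'\times V^*$. Exactly one component of this variety dominates $V^*$, and it has dimension four. It also dominates $V'$, as otherwise its fibres would be whole surfaces $v^\perp$ and Lemma \ref{gauss} b) would give $\gamma^*(b)\in V'$. So it has a dense open subset $I$, defined over $F$, with open images $A\subset V'$ and $B\subset V^*$, such that $I\to A$ and $I\to B$ are smooth and all their fibres are irreducible curves. Write $I_b\subset A$ for the fibre over $b$.

\emph{Step 2: walks.} No non-constant rational function on $V'$ is constant on the general $I_b$. Indeed, choose a birational model $W'$ on which the function is a morphism to $\PP^1$. By \eqref{irred} this morphism has degree zero on the class $H_1H_2$. So it is constant on $W'_b$ for general $b\in\cP^*$. But two general points of $W'$ lie on such a curve.

The walks $a_0,b_1,a_1,\ldots,b_k,a_k$ in the bipartite graph $I$ form an irreducible variety $P_k$ of dimension $3+2k$. Those with $a_0$ fixed also form an irreducible variety; let $Y_k(a_0)\subset A$ be the closure of the set of their endpoints. These irreducible sets increase with $k$. As the two projections of $I$ are open maps, the sequence is constant once two consecutive terms agree. So $Y_3(a_0)$ is the closure of the set of all points of $A$ that can be reached from $a_0$.

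The rational map $a_0\mapsto Y_3(a_0)$ to a Chow variety is therefore constant on the general $I_b$, and hence constant. Since $a_0\in Y_3(a_0)$, we get $Y_3(a_0)=A$ for general $a_0$. Thus $P_3\to A\times A$ is dominant.

\emph{Step 3: equidistribution.} For real functions on $A(p)$ or on $B(p)$ put $\langle f,f'\rangle=p^{-3}\sum ff'$. Define
\[
(\mathsf Mf)(b)=\frac1p\sum_{a\in I_b(p)}f(a),\qquad\mathsf T=\mathsf M^*\mathsf M.
\]
The operator $\mathsf T$ is positive semidefinite and takes bounded functions to bounded functions. Let $f$ be the characteristic function of $\cU\cap A(p)$ minus its mean $\alpha$, so $\alpha\geq c-o(1)$.

Let $A'\subset A(p)$ be definable, and take the cover given by Result \ref{FS}. By \eqref{irred}, its geometric monodromy group does not shrink on restriction to the general $I_b$. So by Chebotarev's theorem, $\mathsf M1_{A'}$ equals the density of $A'$ up to $o(1)$ at all but $o(p^3)$ points $b$. As $\mathsf M^*1=1+o(1)$ and $f$ has mean zero,
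\begin{equation}\label{definable}
\langle1_{A'},\mathsf Tf\rangle=\langle\mathsf M1_{A'},\mathsf Mf\rangle=o(1).
\end{equation}

Outside a proper closed subset of $A\times A$, the fibre of $P_3$ over $(a,a')$ has $(\nu(a,a')+o(1))p^3$ rational points. Here $\nu$ is the number of its three-dimensional components defined over $\GF(p)$, a bounded function with definable level sets. The walks over the exceptional subset form a proper closed subset of $P_3$, so there are $O(p^8)$ of them. Setting $\nu=0$ on that subset, we obtain
\[
\langle\mathsf T^3f,\mathsf Tf\rangle=p^{-6}\sum_{a,a'}\nu(a,a')f(a)\,(\mathsf Tf)(a')+o(1).
\]
Apply Result \ref{Tao} to the level sets of $\nu$. With an error of $o(1)$, it allows us to replace $\nu$ by a linear combination of boundedly many products of characteristic functions of definable sets, with bounded coefficients. So $\langle\mathsf T^4f,f\rangle=o(1)$ by \eqref{definable}. By the spectral theorem and H\"older's inequality,
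\[
\langle\mathsf Mf,\mathsf Mf\rangle^4=\langle\mathsf Tf,f\rangle^4\leq\langle\mathsf T^4f,f\rangle\langle f,f\rangle^3=o(1).
\]
Thus all but $o(p^3)$ lines of $V^*(p)$ contain at least $\alpha p/2$ points of $\cU$, which is the desired contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Proposition \ref{one} and its dual, $\cU\subset V(p)$ and $\cU^*\subset V^*(p)$. So Result \ref{LW} and \eqref{tangents} give
\begin{equation}\label{full}
|V(p)\setminus\cU|=o(p^3),\quad|V^*(p)\setminus\cU^*|=o(p^3),\quad\sum_{b\in\cU^*}|V_b(p)|=o(p^4).
\end{equation}
We go through the three cases of Lemma \ref{types}.

\subsubsection{$d=1$}

The equation of $V$ is a Hermitian form of rank two or three. In rank two, $V(p)$ is a union of $p+1$ lines, which contain at most $(p+1)^2$ points of $\cU$. So the rank is three. Then $V(p)$ is a Hermitian curve, and it equals $\cU$ because both sets have $p^3+1$ points.

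\subsubsection{$d=4$}

The components of the curves $W_b$ define a double cover of an open subset of $V^*$. If this cover were irreducible, then by Result \ref{LW} both components would be defined over $\GF(p)$ for $(\frac12+o(1))p^3$ points $b\in V^*(p)$. This contradicts \eqref{full}. So over $\overline F$ the curves $C_1$ and $C_2$ form two separate families.

Fix a general $\ell'$. Let $\Gamma$ be a component of the plane curve $\{\ell\colon(\ell,\ell')\in V^*\}$, and let $e$ be its degree. We obtain two families of curves $C_1(\ell)$ and $C_2(\ell)$ on $T$, parametrised by an open subset of $\Gamma$. The first projection $T\to\PP^2$ has degree four, and each $C_i(\ell)$ is a double cover of $\ell$.

A general point $x\in\PP^2$ lies on $e$ lines $\ell\in\Gamma$. For each of them, two of the four preimages of $x$ lie on $C_1(\ell)$ and the other two lie on $C_2(\ell)$. As $T$ is irreducible, each preimage lies on the same number of curves of the first family. So each lies on $e/2$ curves of either family.

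Count the triples $(w,\ell_1,\ell_2)$ with $w$ over $x$ and $w\in C_1(\ell_1)\cap C_2(\ell_2)$. Counting by $w$, there are $4(e/2)^2=e^2$ of them. On the other hand, $\ell_1$ and $\ell_2$ are distinct lines through $x$, and $C_1C_2=1$, so there are at most $e(e-1)$. Hence this case does not occur.

\subsubsection{The main case, $d=2$}

For general $b\in\cP^*$, the section $V_b$ is an irreducible curve of bidegree $(2,2)$ on $\PP^1\times\PP^1$ with geometric genus zero. So it has exactly one singular point. By Bertini's theorem, its singular points are precisely its points on the singular locus of $V$. Hence this locus contains exactly one irreducible surface $S$ with $H_1H_2S\neq0$, and $H_1H_2S=1$. By uniqueness $S$ is defined over the ground field. We return to $\GF(p)$ and apply Lemma \ref{curves} c).

Suppose that $S$ is the graph of a projectivity, and let $b=(\ell,\ell')$ be a line of the Baer subplane $S(p)$. Then $S_b$ is a curve of bidegree $(1,1)$ along which $V$ is singular. So $V_b$ is either $2S_b$ or all of $\ell\times\ell'$. Every point outside the subplane lies on exactly one such line. Hence $V(p)$ consists of the subplane and $O(p)$ full lines, and it contains only $O(p^2)$ points of $\cU$. This is a contradiction.

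So we may assume that $S$ is given by $x_0=x_0'=0$. The equation of $V$ lies in the ideal $(x_0,x_0')^2$. Therefore, in the Andr\'e--Bruck--Bose representation with $\ell_\infty\colon x_0=0$, the affine part of $V$ is an irreducible quadric $Q$. Let $Q_\infty$ be its quadric at infinity, given by the quadratic part $\varphi$ of the equation. As $d=2$, the terms of $\varphi$ that involve only $x_1,x_2$ give a non-zero binary quadratic form. A spread line inside $Q_\infty$ corresponds to a zero of this form, so there are at most two such spread lines.

By \eqref{full}, all but $o(p^3)$ tangents contain fewer than $p-1$ points of $Q$. Each point of $\ell_\infty\setminus\cU$ lies on at least $p$ affine tangents, and each of these contains an affine point of $\cU$, hence a point of $Q$. An affine plane section of $Q$ with at least one and fewer than $p-1$ points is a pair of conjugate intersecting lines. Its line at infinity has no rational point on $Q_\infty$.

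So all but $o(p^2)$ spread lines miss $Q_\infty(p)$, and $|Q_\infty(p)|=o(p^2)$. By the classification of quadrics in $\PG(3,p)$, the form $\varphi$ is anisotropic of rank two. After an affine change of coordinates over $\GF(p)$, the equation of $Q$ is
\[
\varphi(u_1,u_2)=1\qquad\text{or}\qquad\varphi(u_1,u_2)=u_3.
\]
In the first case every plane whose line at infinity misses $Q_\infty(p)$ contains $p+1$ points of $Q$, contrary to what we have just seen. So $Q$ is a cone over an elliptic quadric. Its vertex is the direction of the $u_4$-axis, and its rational points at infinity form a line $s_0$ through the vertex.

Let $s$ be the spread line through the vertex, and suppose that $s\neq s_0$. The affine planes through $s$ project to a parallel class of lines in the space with coordinates $u_1,u_2,u_3$, and these lines are not parallel to the $u_3$-axis. Exactly $p(p-1)/2$ of them meet the paraboloid $\varphi(u_1,u_2)=u_3$ in two points. The corresponding lines of $\PG(2,p^2)$ contain $2p$ points of $Q$ each, and at most $p+1$ of these belong to $\cU$. So $|V(p)\setminus\cU|\geq p(p-1)^2/2$, contradicting \eqref{full}.

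Thus $s_0$ is a spread line, and $Q$ defines an orthogonal Buekenhout--Metz unital $\cU'$. We have $\cU\setminus\cU'\subset\ell_\infty$, so $|\cU'\setminus\cU|=|\cU\setminus\cU'|\leq p+1$. Suppose that $P\in\cU'\setminus\cU$. At least $p$ of the $p+1$ tangents of $\cU$ through $P$ are secants of $\cU'$. Each of them contains at least $p-1$ further points of $\cU'\setminus\cU$, which gives $p(p-1)\leq p+1$, a contradiction. So $\cU=\cU'$.

In every case that can occur, $\cU$ is an orthogonal Buekenhout--Metz unital. This contradicts the choice of $\cU$ and proves Theorem \ref{main}. \hfill$\Box$

\begin{remark}
The passage to characteristic zero gives no explicit value of $p_0$, so the problem remains open for small primes. It also remains open when $q$ is not a prime. There the intersection numbers yield the conclusion of Lemma \ref{orth} only for some of the forms of degree $q-1$, and the arguments with derivatives in Section \ref{sec:mod} break down. Some restriction on $q$ is needed for the conclusion of Theorem \ref{main}, since cones over Suzuki--Tits ovoids give unitals that are not orthogonal.
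\end{remark}

\end{document}
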